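\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\title{Flops and nilpotent cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\pro}[1]{\paragraph{(4.#1)}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\N}{\mathcal N}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Yb}{\overline{\mathcal Y}}
\newcommand{\Z}{\mathcal Z}
\newcommand{\B}{\mathcal B}
\newcommand{\Li}{\mathcal L}
\newcommand{\g}{\mathfrak g}
\newcommand{\gt}{\widetilde{\mathfrak g}}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
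\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\R}{\mathbf R}
\renewcommand{\L}{\mathbf L}
\newcommand{\D}{\operatorname{D}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\lra}{\longrightarrow}

\begin{document}
\maketitle

\section{Introduction}

In this paper we use Springer theory to study flops in higher dimensions.
A Gorenstein terminal threefold singularity has a Du Val hyperplane section
\cite{Re}. A Du Val singularity is, up to a smooth factor, the singularity of
the nilpotent cone of a simply laced Lie algebra at a subregular element
\cite{Sl}. Our idea is to allow an arbitrary nilpotent element here.

We say that a variety has \emph{compound nilpotent singularities} if through
each point there passes a complete intersection which has, up to a smooth
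factor, the singularity of such a nilpotent cone at one of its points
(Definition \ref{def}). Our main result is

\begin{thm}
\label{main}
Let $X$ be a quasi-projective variety, of any dimension, with compound
nilpotent singularities. If $Y_1\to X$ and $Y_2\to X$ are projective crepant
resolutions, then the categories $\D^b(Y_1)$ and $\D^b(Y_2)$ are equivalent.
\end{thm}

We deduce this from a statement about a single flop, in which the varieties
may be singular and the functor is explicit.

\begin{thm}
\label{flop}
Let $X$ be as above, and let $f\colon Y\to X$ be a small projective
birational morphism with $Y$ normal. Let $Y^+\to X$ be the flop of $f$ with
respect to an $f$-ample line bundle. If $p$ and $q$ are the projections from
$Y\times_X Y^+$, then
\[\R q_*\circ\L p^*\colon\D^b(Y)\lra\D^b(Y^+)\]
is an equivalence. Moreover $Y$ is non-singular if and only if $Y^+$ is.
\end{thm}

For terminal threefolds Theorem \ref{main} is the theorem of T.~Bridgeland
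\cite{Br}, and Theorem \ref{flop} is due to J.-C.~Chen \cite{Ch}.
M.~Van den Bergh \cite{VdB}, and A.~Bodzenta and A.~Bondal \cite{BB}, extended
these results to flops of any dimension with fibres of dimension at most one
over hypersurface singularities of multiplicity two. In our theorems the
dimension of the fibres, the multiplicity and the embedding codimension are all
unbounded, and every simply laced flag variety $G/P$ occurs as a fibre.

Three special cases with large fibres were known. The flops of the
Grothendieck--Springer resolution were treated by R.~Bezrukavnikov and
S.~Riche \cite{BR}, whose theorem is our main tool. Determinantal
hypersurfaces were treated by Q.~Jiang and N.C.~Leung \cite{JL}. When $X$ is
itself symplectic, D.~Kaledin \cite{Kal} constructed equivalences locally on
$X$. Here $X$ is locally an arbitrary deformation of a nilpotent cone, not
necessarily a Poisson one, and the resolution of $X$ need not resolve the cone.
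Some hypothesis on $X$ is needed in Theorem \ref{flop}, since Y.~Namikawa
\cite{Na} found a flop for which the fibre product does not give an
equivalence.

\medskip

To explain the proof, consider first the Atiyah flop. A threefold node is the
variety of pairs consisting of a matrix $\xi\in\mathfrak{sl}_2$ and an
eigenvalue of $\xi$. One small resolution parameterises eigenlines for the
chosen eigenvalue, and the other parameterises eigenlines for its negative.

There is a similar picture for any Levi subgroup $L$ of a semisimple group
$G$. The Lie algebra $\g$ has a finite cover $\X_L$, and each parabolic
subgroup $P$ with Levi factor $L$ gives a small resolution
$\Y_P=G\times^P\fp$ of this cover. Opposite parabolic subgroups give a flop
\[\Y_P\lra\X_L\longleftarrow\Y_{P^-},\]
which we call the \emph{universal flop}.

Most of our effort goes into two facts about this diagram. The first is that
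its fibre product induces a derived equivalence. After a finite flat base
change both sides are resolved by the Grothendieck--Springer variety, on whose
derived category the braid group acts. We show that the functor attached to
the longest element of the Weyl group descends, and we identify its kernel
using Soergel bimodules.

The second fact is that $\Y_P$ is rigid when $G$ is simply laced. It follows
that every flop over a compound nilpotent singularity is, formally locally, a
pull-back of a universal flop. For threefolds this is the description of small
resolutions due to H.~Pinkham \cite{Pi} and to S.~Katz and D.R.~Morrison
\cite{KaM}.

Bondal and D.~Orlov \cite{BO} conjectured that Theorem \ref{main} holds with no
hypothesis on the singularities, and we do not prove this. We also do not
treat deformations of an arbitrary symplectic singularity which has a
symplectic resolution. Namikawa's example shows that a different kernel would
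be needed there.

\medskip

Section 2 collects some facts about base change. In Section 3 we define
compound nilpotent singularities and state the two results on the universal
flop, Theorems \ref{univ} and \ref{rigid}. Section 4 deduces Theorems
\ref{main} and \ref{flop} from them. They are proved in Sections 5 and 6
respectively.

\medskip

\noindent{\bf Notation.} Schemes are separated, noetherian and defined over
$\C$. We write $\D(X)$ for the unbounded derived category of quasi-coherent
sheaves, and $\D^b(X)$ for the bounded derived category of coherent sheaves.
A triangulated subcategory is \emph{localizing} if it is closed under direct
sums. A birational morphism is \emph{small} if it contracts no divisor. The
flop of a small morphism $f\colon Y\to X$ with respect to an $f$-ample line
bundle $A$ is $\Proj_X\bigoplus_{m\geq0}f_*A^{-m}$. It exists whenever $X$ is
canonical \cite{BCHM}.

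\section{Base change}

This section shows that the conclusion of Theorem \ref{flop} can be checked
locally and survives suitable pull-backs. Arguments of this kind go back to
Chen \cite{Ch}.

Given projective morphisms $Y\to X\leftarrow Y^+$, put $Z=Y\times_XY^+$ and let
$p$ and $q$ be the projections. The functor
\[\Phi=\R q_*\circ\L p^*\colon\D(Y)\lra\D(Y^+)\]
commutes with direct sums, and has the right adjoint $\Psi=\R p_*\circ q^!$.

\begin{defn}
We call $(Y,Y^+)$ a \emph{Fourier--Mukai pair} over $X$ if $p$ and $q$ have
finite Tor-dimension and $\Phi$ is an equivalence.
\end{defn}

\noindent In that case $\Phi$ and $\Psi$ preserve bounded coherent complexes,
so they give an equivalence $\D^b(Y)\cong\D^b(Y^+)$. They also preserve perfect
complexes, which are the compact objects. Hence $Y$ is regular precisely when
$Y^+$ is.

\begin{lemma}
\label{descent}
Let $X_i\to X$ be flat morphisms whose images cover $X$. If the pull-back of
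$(Y,Y^+)$ to each $X_i$ is a Fourier--Mukai pair, then so is $(Y,Y^+)$.
\end{lemma}

\begin{proof}
Finite Tor-dimension can be checked after faithfully flat base change. Since
$q$ is proper and of finite Tor-dimension, $q^!$ commutes with flat base change
\cite[Section 4.7]{Li}. The same is therefore true of $\Phi$, of $\Psi$, and of
the unit and counit of the adjunction. The unit and counit become isomorphisms
over each $X_i$, so they are isomorphisms.
\end{proof}

\begin{lemma}
\label{pullback}
Let $(Y,Y^+)$ be a Fourier--Mukai pair over $X$. Let $u\colon X'\to X$ be an
affine morphism which is Tor-independent of $Y$, $Y^+$ and $Z$. Then the
pull-back of $(Y,Y^+)$ to $X'$ is a Fourier--Mukai pair.
\end{lemma}

\begin{proof}
Use primes for pull-backs, and write $u$ for each base change of $u$.
Tor-independence shows that $p'$ and $q'$ have finite Tor-dimension. It also
gives isomorphisms
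\[\Phi'\circ\L u^*\cong\L u^*\circ\Phi,\qquad
u_*\circ\Phi'\cong\Phi\circ u_*,\]
which correspond under adjunction. So for $E\in\D(Y)$ and $F\in\D(Y')$ the map
induced by $\Phi'$ on morphisms is the bijection
\[\Hom(\L u^*E,F)=\Hom(E,u_*F)\cong\Hom(\Phi E,\Phi u_*F)
=\Hom(\Phi'\L u^*E,\Phi'F).\]
Since $u$ is affine, the objects $\L u^*E$ generate $\D(Y')$ as a localizing
subcategory. Hence $\Phi'$ is fully faithful. Its image is localizing and
contains all objects $\L u^*\Phi E$, so it is the whole category.
\end{proof}

\section{Compound nilpotent singularities}

Here we introduce the universal flop, and describe what a crepant morphism does
to a nilpotent cone contained in its base.

Let $G$ be a simply connected semisimple group of rank $r$, with maximal torus
$T$, Borel subgroup $B\supset T$ and Weyl group $W$. We take the roots of $\fb$
to be the negative ones, so that dominant weights give nef line bundles on
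$G/B$. The nilpotent cone $\N$ is the zero fibre of the adjoint quotient map
$\chi\colon\g\to\fc=\ft/W$.

Let $P$ be a parabolic subgroup with Levi factor $L\supset T$, and write
$\fp=\fl\oplus\fu$. Put
\[\fc_L=\ft/W_L,\qquad \X_L=\g\times_{\fc}\fc_L,\qquad \Y_P=G\times^P\fp.\]
The inclusion $\fp\subset\g$ and the projection $\fp\to\fl\to\fc_L$ define a
projective morphism $f_P\colon\Y_P\to\X_L$. We shall use the following standard
facts \cite{BM,CG,Ko2,Sl}.

\begin{description}
\item[(S1)] The varieties $\X_L$ and $\Y_P$ are flat over $\fc_L$, with normal,
irreducible, Gorenstein fibres. The fibres over $0$ are $\N$ and
$\N_P=G\times^P(\N_{\fl}+\fu)$, where $\N_{\fl}$ is the nilpotent cone of
$\fl$.

\item[(S2)] The morphism $f_P$ is a small resolution and $\Y_P$ has trivial
canonical bundle. Hence $\R f_{P*}\OO=\OO$, and $f_P$ is an isomorphism
precisely over the smooth locus of $\X_L$. This locus contains all points lying
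over regular elements of $\g$. The points of $\Y_P$ lying over non-regular
elements have codimension at least two.

\item[(S3)] The Springer resolution $\N_B\to\N$ is crepant, and it factors
through $\N_P$. The Steinberg variety $\N_B\times_{\N}\N_B$ has the same
dimension as $\N$.
\end{description}

A character $\lambda$ of $L$ defines line bundles $\Li(\lambda)$ on $G/P$ and
on $\Y_P$. It is ample on $G/P$ precisely when $-\lambda$ is ample on $G/P^-$,
where $P^-$ is the opposite parabolic subgroup.

\begin{lemma}
\label{transform}
The line bundles $\Li(\lambda)$ on $\Y_P$ and on $\Y_{P^-}$ are isomorphic over
the smooth locus of $\X_L$.
\end{lemma}

\begin{proof}
Let $\fl^\circ\subset\fl$ be the set of elements acting invertibly on $\g/\fl$.
It is the inverse image of an open subset of $\fc_L$. Over this open subset both
varieties are equal to $G\times^L\fl^\circ$, and the two line bundles agree.
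By (S1), each prime divisor in the complement is the pull-back of a prime
divisor on the affine space $\fc_L$, and so is principal.
\end{proof}

\begin{defn}
\label{def}
A \emph{nilpotent chart} at a point $x$ of a variety $X$ consists of
\begin{description}
\item[(a)] a smooth morphism $X'\to X$ from an affine variety, and a point
$x'\in X'$ lying over $x$,
\item[(b)] a regular sequence $t=(t_1,\ldots,t_c)$ on $X'$, whose zero scheme
$X_0$ contains $x'$,
\item[(c)] an \'etale morphism $X_0\to\N$ to the nilpotent cone of a simply
laced semisimple Lie algebra, possibly zero.
\end{description}
We say that $X$ has \emph{compound nilpotent singularities} if it has a
nilpotent chart at every closed point.
\end{defn}

\noindent The variety $\N$ is Gorenstein with rational singularities. By
Elkik's theorem \cite{El} these properties pass from a Cartier divisor to a
neighbourhood of it. So compound nilpotent singularities are Gorenstein and
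canonical.

\begin{example}
(a) A point lying on a complete intersection surface with a Du Val singularity
has a nilpotent chart, by the theorem of Brieskorn and Slodowy \cite{Sl}. A
terminal threefold with a crepant resolution is Gorenstein, and hence compound
Du Val \cite{Re}. So Theorem \ref{main} contains \cite[Theorem 1.1]{Br}.

(b) Let $h\colon\g\times\C^c\to\fc$ be any morphism with $h(\xi,0)=0$. The
scheme defined by $\chi(\xi)=h(\xi,t)$ has a nilpotent chart at each of its
points with $t=0$.

(c) Every fibre of $\chi$ is a homogeneous bundle whose fibre is the nilpotent
cone of a Levi subalgebra. So if $\g$ is simply laced and $S\to\fc$ is any
morphism from a smooth variety, then $\g\times_{\fc}S$ has compound nilpotent
singularities. For $S=\ft$ the origin has multiplicity $|W|$, and its fibre in
the resolution $\Y_B$ is $G/B$.

(d) The hypersurface $\det\xi=0$ in $\mathfrak{gl}_m$ contains the nilpotent
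cone as a complete intersection. Hence so does, locally and up to a smooth
factor, the degeneracy divisor of any map between vector bundles of equal rank
which is transverse to the rank strata.
\end{example}

We need the following theorem of M.~Lehn, Y.~Namikawa, C.~Sorger and
D.~van Straten \cite[Theorem 1.3]{LNSS}. If $\g$ is simple and simply laced,
and $e\in\N$ is not regular, then restriction to the Springer fibre $F_e$ is an
isomorphism
\begin{equation}
\label{lnss}
H^2(G/B,\mathbb Q)\lra H^2(F_e,\mathbb Q).
\end{equation}
Springer fibres are connected and have no odd cohomology. So the same holds for
semisimple simply laced $\g$, provided no component of $e$ is regular.

\begin{prop}
\label{central}
Let $f\colon Y\to X$ be a projective, birational, crepant morphism of normal
varieties, and let $A$ be an $f$-ample line bundle. If $X$ has a nilpotent chart
at $x$, then it has one with the following properties.
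\begin{description}
\item[(a)] The sequence $t$ is regular on $Y\times_XX'$.
\item[(b)] Its zero scheme $Y_0$ is isomorphic over $X_0$ to
$X_0\times_{\N}\N_P$, for some parabolic subgroup $P\supset B$.
\item[(c)] A positive power of $A|_{Y_0}$ is isomorphic to $\Li(\lambda)$, for
some character $\lambda$ which is ample on $G/P$.
\end{description}
\end{prop}

\begin{proof}
Replace $X$ by $X'$, which we shall shrink freely. Let $e\in\N$ be the image of
$x$. If the component of $e$ in some simple factor is regular, the
corresponding factor of $\N$ is smooth there, and we remove it by adding local
coordinates to $t$. So we may assume that no component of $e$ is regular.

Let $H\subset X$ be the divisor $t_1=0$. It is canonical by Elkik's theorem, so
the pair $(X,H)$ is purely log terminal by inversion of adjunction
\cite[Theorem 5.50]{KM}. An exceptional component of $f^*H$ would have
discrepancy at most $-1$ for this pair. Hence $f^*H$ is the strict transform of
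$H$. The pair $(Y,f^*H)$ is also purely log terminal, so $f^*H$ is normal
\cite[Proposition 5.51]{KM}, and it is crepant over $H$ by adjunction. Repeating
this argument proves (a). It also shows that $Y_0$ is a normal variety,
birational and crepant over $X_0$.

Put $\widetilde X_0=X_0\times_{\N}\N_B$. This is a crepant resolution of $X_0$,
so every prime divisor of $Y_0$ appears as a divisor on $\widetilde X_0$. We may
assume that $A$ is globally generated. Let $\widetilde A$ be its pull-back under
the rational map $\widetilde X_0\dashrightarrow Y_0$. Then $\widetilde A$ has no
fixed divisor, and it has the same section ring as $A|_{Y_0}$.

By (\ref{lnss}), after taking a power of $A$, there is a weight $\lambda$ such
that $\widetilde A\otimes\Li(-\lambda)$ has zero Chern class on the fibre over
$x$. Since $X_0$ has rational singularities, the exponential sequence shows
that this line bundle is trivial near the fibre. So we may assume that
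$\widetilde A\cong\Li(\lambda)$.

Let $\alpha$ be a simple root. The lines of type $\alpha$ in the fibres of
$\N_B\to\N$ sweep out a divisor. Its image consists of those nilpotent elements
whose component in the simple factor containing $\alpha$ is not regular, and
therefore contains $e$. Hence $\widetilde X_0$ contains such a line which is
not in the base locus of $\widetilde A$. This gives
$\langle\lambda,\alpha^\vee\rangle\geq0$.

Thus $\lambda$ is dominant, and it is ample on $G/P$ for a unique $P\supset B$.
Since $\N_P$ is normal and $\N_B\to\N_P$ is birational, $\Proj$ of the section
ring of $\widetilde A$ is $X_0\times_{\N}\N_P$. This proves (b) and (c).
\end{proof}

\begin{cor}
\label{closed}
If $X$ has compound nilpotent singularities and $Y\to X$ is projective,
birational and crepant, with $Y$ normal, then $Y$ has compound nilpotent
singularities.
\end{cor}

\begin{proof}
The variety $\N_P$ is locally the product of $\N_{\fl}$ with an affine space,
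and $[\fl,\fl]$ is simply laced. Adding lifts of the coordinates of this affine
space to $t$ gives a chart at each point of $Y$ over $x$.
\end{proof}

We can now state the two results on which everything rests. Their proofs occupy
Sections 5 and 6.

\begin{thm}
\label{univ}
For any semisimple group $G$ and any parabolic subgroup $P$, the varieties
$\Y_P$ and $\Y_{P^-}$ form a Fourier--Mukai pair over $\X_L$. Their fibre
product $\Z$ is flat over $\fc_L$.
\end{thm}

\begin{thm}
\label{rigid}
If $G$ is simply laced, then $H^i(\Y_P,T_{\Y_P})=0$ for all $i>0$.
\end{thm}

\section{Reduction to the universal flop}

Taking Theorems \ref{univ} and \ref{rigid} for granted, we now prove Theorems
\ref{flop} and \ref{main}.

\pro{1} Let $f\colon Y\to X$ be as in Theorem \ref{flop}, and let $A$ be the
line bundle defining the flop. Since $f$ is small and $X$ is Gorenstein, $f$ is
crepant. Fix a closed point $x\in X$ and a chart as in Proposition
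\ref{central}. Replacing $A$ by a power, we may assume that
$A|_{Y_0}\cong\Li(\lambda)$.

By Lemma \ref{descent}, it is enough to show that $(Y,Y^+)$ becomes a
Fourier--Mukai pair over the complete local ring of $X'$ at $x'$. From here to
(4.6) we write $X$ for the spectrum of this ring and $n$ for its dimension. We
write $Y$, $Y^+$, $X_0$ and $Y_0$ for the corresponding pull-backs. They are
normal by excellence, and $X_0\to\N$ is a regular morphism.

\pro{2} The morphism $g_0\colon Y_0\to\N_P\subset\Y_P$ extends to a morphism
$g\colon Y\to\Y_P$.

\begin{proof}
By (S1), $\N_P$ is cut out in $\Y_P$ by a regular sequence of global functions.
The Koszul complex, (S2) and Theorem \ref{rigid} show that the restrictions of
$\OO$ and $T_{\Y_P}$ to $\N_P$ have no higher cohomology. By flat base change,
\begin{equation}
\label{van}
H^1(Y_0,\OO_{Y_0})=0,\qquad H^1(Y_0,g_0^*T_{\Y_P})=0.
\end{equation}
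Let $J\subset\OO_Y$ be the ideal generated by $t$. Each $J^k/J^{k+1}$ is a free
$\OO_{Y_0}$-module. Since $\Y_P$ is smooth, the obstruction to extending $g_0$
from one infinitesimal neighbourhood of $Y_0$ to the next lies in
$H^1(Y_0,g_0^*T_{\Y_P}\otimes J^k/J^{k+1})$, which is zero. So $g_0$ extends to
the formal completion of $Y$ along $Y_0$. The ring $\OO(X)$ is $t$-adically
complete and $Y$ is proper over it, so this extension is algebraic
\cite[5.4.1]{EGA}.
\end{proof}

Since $\X_L$ is affine and $f_*\OO_Y=\OO_X$, the morphism $g$ lies over a
morphism $u\colon X\to\X_L$. This extends the given morphism $X_0\to\N$.

\pro{3} Let $\mathcal V$ be a projective $\X_L$-scheme which is flat over
$\fc_L$. Then $u$ is Tor-independent of $\mathcal V$, and $t$ is a regular
sequence on $X\times_{\X_L}\mathcal V$.

\begin{proof}
Embed $\mathcal V$ in a projective space over $\X_L$, and let $E$ be the derived
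pull-back of $\OO_{\mathcal V}$ to the projective space over $X$. It has
coherent cohomology, in degrees at most zero.

Both $\mathcal V$ and $\X_L$ are flat over $\fc_L$, so $\mathcal V$ is
Tor-independent of $\N$. Since $X_0\to\N$ is flat, it is also Tor-independent
of $X_0$. In other words, the tensor product of $E$ with the Koszul complex of
$t$ is a sheaf.

Now suppose that the cone of multiplication by $t_j$ on a complex $F$ with
coherent cohomology has no cohomology in negative degrees. Then $t_j$ is
surjective on $H^i(F)$ for $i<0$, and injective on $H^0(F)$. Every closed point
lies over the closed point of $X$, so Nakayama's lemma gives $H^i(F)=0$ for
$i<0$. Removing the $t_j$ from the Koszul complex one at a time proves both
claims.
\end{proof}

\pro{4} The morphism $Y\to X\times_{\X_L}\Y_P$ is an isomorphism, and
$A\cong g^*\Li(\lambda)$.

\begin{proof}
It is a morphism of proper $X$-schemes which is an isomorphism modulo $t$. So it
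is a closed embedding, with ideal sheaf $K$, say. Since $t$ is regular on $Y$ we
have $K/tK=0$, and hence $K=0$.

By (\ref{van}) and the theorem on formal functions, a trivialising section of
$A\otimes g^*\Li(-\lambda)$ on $Y_0$ extends to $Y$. The extension vanishes at no
closed point.
\end{proof}

\pro{5} The scheme $Y^-=X\times_{\X_L}\Y_{P^-}$ is isomorphic to $Y^+$ over $X$.

\begin{proof}
By (4.3), $t$ is regular on $Y^-$. Its zero scheme $X_0\times_{\N}\N_{P^-}$ is
normal, connected, of dimension $n-c$, and contains every closed point. So
$Y^-$ is normal and irreducible of dimension $n$.

Let $U\subset X$ be the inverse image of the smooth locus of $\X_L$. By (S2),
both $Y$ and $Y^-$ are isomorphic to $X$ over $U$. By (S2), (4.4) and Zariski's
main theorem, the fibres of $f$ over all other points have positive dimension.
Since $f$ is small, $X\setminus U$ has dimension at most $n-3$.

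The variety $\N_{P^-}\times_{\N}\N_{P^-}$ is an image of the Steinberg variety.
By (S3), the zero scheme of $t$ in $Y^-\times_XY^-$ therefore has dimension at
most $n-c$. Hence $Y^-\times_XY^-$ has dimension at most $n$. If a prime divisor
$E\subset Y^-$ lay over $X\setminus U$, we would have
\[\dim E\times_XE\geq2(n-1)-(n-3)=n+1.\]
So there is no such divisor.

The line bundle $\Li(-\lambda)$ is ample on $Y^-$. By Lemma \ref{transform} and
(4.4) it agrees with $A^{-1}$ over $U$. Therefore
\[Y^-=\Proj\bigoplus_{m\geq0}H^0(U,A^{-m})=Y^+.\qedhere\]
\end{proof}

\pro{6} By (S1) and Theorem \ref{univ}, the schemes $\Y_P$, $\Y_{P^-}$ and $\Z$
are flat over $\fc_L$. By (4.3), the affine morphism $u$ is Tor-independent of
all three. By (4.4) and (4.5), the pair $(Y,Y^+)$ is the pull-back of
$(\Y_P,\Y_{P^-})$ along $u$. So it is a Fourier--Mukai pair, by Theorem
\ref{univ} and Lemma \ref{pullback}. This proves Theorem \ref{flop}.

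\pro{7} Now let $X$, $Y_1$ and $Y_2$ be as in Theorem \ref{main}. Both $Y_i$ are
minimal models over $X$, so they are joined by a finite sequence of flops over
$X$ (see \cite[Corollary 1.1.3]{BCHM}, and also \cite{Kaw}). The base of each
flop is a normal variety which is projective, birational and crepant over $X$.
By Corollary \ref{closed} it has compound nilpotent singularities. Applying
Theorem \ref{flop} to each flop proves Theorem \ref{main}.

\section{The universal flop}

This section proves Theorem \ref{univ}. Write $\gt=\Y_B$ and
$\X=\X_T=\g\times_{\fc}\ft$.

A set $I$ of simple reflections determines a parabolic subgroup $P\supset B$
with Levi factor $L$ and Weyl group $W_I$. We write $\Y_I$ for $\Y_P$. The
natural morphism $\pi_I\colon\gt\to\Y_I$ factors as
\[\gt\xrightarrow{\ \mu_I\ }\Yb_I=\Y_I\times_{\fc_L}\ft\lra\Y_I.\]
Locally $\mu_I$ is a smooth base change of the map $\gt\to\X$ for the group $L$.
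Hence $\R\mu_{I*}\OO=\OO$, and $\R\pi_{I*}\OO$ is a trivial vector bundle.

By a \emph{kernel} we mean an object of $\D^b(\gt\times\gt)$ supported on
$\gt\times_{\g}\gt$. It defines a functor from the first factor to the second.
We write $\circ$ for convolution, in the order of composition of functors.

The group $W$ acts on $\X$, and hence on the regular semisimple part of $\gt$.
Let $Z_w\subset\gt\times\gt$ be the closure of the graph of $w$, and put
$T_w=\OO_{Z_w}$.

\begin{thm}[Bezrukavnikov and Riche {\cite[Sections 1 and 2]{BR}}]
\label{br}
The varieties $Z_w$ are Cohen--Macaulay, the kernels $T_w$ are invertible, and
$T_v\circ T_w\cong T_{vw}$ whenever $\ell(vw)=\ell(v)+\ell(w)$.
\end{thm}

Consider the first projection of $\gt\times_{\g}\gt$ to $\ft$. By (S3), its
fibre over $0$ has dimension $\dim\g-r$. By semicontinuity and the action of
dilations, no fibre has larger dimension. In particular each $Z_w$ is flat over
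$\ft$.

The scheme $Z_I=\gt\times_{\Y_I}\gt$ is locally defined by $\dim\g$ equations
in $\gt\times\gt$. By the same dimension count it is a local complete
intersection, flat over $\ft$, with trivial canonical bundle. It is therefore
the reduced union of the $Z_w$ with $w\in W_I$. Its structure sheaf $\Xi_I$ is
the kernel of $\L\pi_I^*\circ\R\pi_{I*}$.

For a simple reflection $s$, the scheme $Z_{\{s\}}$ is the union of $Z_s$ and
the diagonal $\Delta$. The ideal of $Z_s$ in it is the annihilator of the ideal
of $\Delta$, which by duality is $\omega_\Delta\cong\OO_\Delta$. Thus there is
an exact sequence
\begin{equation}
\label{wall}
0\lra T_1\lra\Xi_s\lra T_s\lra0.
\end{equation}

It follows that $T_s$ has no higher direct images under the two projections.
These projections are birational on $Z_s$, so the derived direct image of $T_s$
under each of them is $\OO_{\gt}$. By Theorem \ref{br} the same is true of every
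$T_w$. The projection formula now has two consequences. First,
\begin{equation}
\label{absorb}
T_s\circ\Xi_s\cong\Xi_s\cong\Xi_s\circ T_s.
\end{equation}
Second, convolving a kernel with $T_w$ changes its derived direct image on
$\X\times\X$ only by an automorphism of one factor, given by $w$ or $w^{-1}$.

\begin{defn}
A kernel is \emph{filtered} if it is a sheaf with a finite filtration whose
factors are among the $T_w$. It is \emph{good} if it is a direct summand of a
filtered kernel.
\end{defn}

\begin{lemma}
\label{good}
A good kernel is globally generated, has no higher cohomology, and has no
non-zero subsheaf supported outside the regular semisimple locus. Convolution
with $\Xi_s$, on either side, preserves filtered kernels.
\end{lemma}

\begin{proof}
The three properties hold for $T_w$. Taken together, they pass to extensions
and direct summands.

If $ws>w$, then $T_w\circ\Xi_s$ has the subsheaf $T_w$ with quotient $T_{ws}$,
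by (\ref{wall}) and Theorem \ref{br}. If $ws<w$, then
$T_w\circ\Xi_s\cong T_{ws}\circ\Xi_s$ by (\ref{absorb}). The argument on the
other side is the same.
\end{proof}

Let $w_I=s_1\cdots s_l$ be a reduced expression for the longest element of
$W_I$, and put $S=\OO(\ft)$. W.~Soergel \cite{So} showed that
$S\otimes_{S^{W_I}}S$ is a direct summand of the Bott--Samelson bimodule
$S\otimes_{S^{s_1}}S\otimes\cdots\otimes_{S^{s_l}}S$. The next lemma lifts this
to kernels.

\begin{lemma}
\label{soergel}
The kernel $\Xi_I$ is a direct summand of
$\B=\Xi_{s_1}\circ\cdots\circ\Xi_{s_l}$. In particular, convolution with
$\Xi_I$ preserves good kernels. The ideal sheaf of $Z_{w_I}$ in $Z_I$ is good.
\end{lemma}

\begin{proof}
By the proof of Lemma \ref{good}, $\B$ is filtered by kernels $T_w$ with
$w\in W_I$. The factor $T_{w_I}$ occurs exactly once, as a quotient of $\B$. The
ideal of $Z_I$ annihilates $\B$ over the regular semisimple locus, and hence
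everywhere. So $\B$ is a sheaf on $Z_I$.

Over the regular locus $\g^{\mathrm{reg}}$, the sheaves $\Xi_I$ and $\B$ are
obtained from Soergel's two bimodules by the flat base change
$\g^{\mathrm{reg}}\to\fc$. So over this locus there are maps
$\Xi_I\to\B\to\Xi_I$ whose composite is the identity.

Let $h\colon Z_I\to\Y_I$ be the projection. Then $V=\R h_*\B$ is a vector
bundle, being an iterated extension of copies of $\R\pi_{I*}\OO$. Since
$h^!\OO\cong\OO$, we have
\[\Hom(\Xi_I,\B)=H^0(\Y_I,V),\qquad\Hom(\B,\Xi_I)=H^0(\Y_I,V^\vee),\]
and the same formulae hold over any open subset of $\Y_I$. The non-regular locus
has codimension at least two in $\Y_I$. So both maps extend, and their composite
is still the identity.

Finally, consider the functor which takes a sheaf to its largest subsheaf
vanishing at the generic point of $Z_{w_I}$. It is additive. It takes $\Xi_I$ to
the ideal sheaf of $Z_{w_I}$, and it takes $\B$ to the kernel of $\B\to T_{w_I}$,
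which is filtered.
\end{proof}

Let $w_0$ be the longest element of $W$, and put $J=w_0Iw_0$. The group $P^-$ is
conjugate to the standard parabolic subgroup defined by $J$. This identifies
$\Y_{P^-}\times_{\fc_L}\ft$ with $\Yb_J$, the maps to $\X$ differing by $w_0$.
Hence $\overline\Z=\Z\times_{\fc_L}\ft$ is the inverse image in
$\Yb_I\times\Yb_J$ of the graph $\Gamma\subset\X\times\X$ of $w_0$. Put
$\mu=\mu_I\times\mu_J$ and $\pi=\pi_I\times\pi_J$.

\begin{lemma}
\label{push}
If $K$ is a good kernel, then $\R\mu_*K$ is a globally generated sheaf.
\end{lemma}

\begin{proof}
Since $\Yb_I\times\Yb_J$ is finite over $\Y_I\times\Y_J$, it is enough to prove
this for $K'=\R\pi_*K$. The object $\L\pi^*K'=\Xi_J\circ K\circ\Xi_I$ is good by
Lemma \ref{soergel}. As $\pi$ is surjective, $K'$ can have no cohomology in
positive degrees, so it is a sheaf.

The bundle $\R\pi_*\OO$ is trivial. By the projection formula, the sections of
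$\pi^*K'$ are therefore generated over $H^0(\gt\times\gt,\OO)$ by the sections of
$K'$. So the sections of $K'$ generate $\pi^*K'$, and hence they generate $K'$.
\end{proof}

\begin{prop}
\label{kernel}
There is an isomorphism $\R\mu_*T_{w_0}\cong\OO_{\overline\Z}$.
\end{prop}

\begin{proof}
Let $\Xi$ be the structure sheaf of $\gt\times_{\g}\gt$. Lemma \ref{soergel},
applied to the set of all simple reflections, gives an exact sequence
\[0\lra K\lra\Xi\lra T_{w_0}\lra0\]
with $K$ good. On global sections the second map is the restriction from
$\X\times_{\g}\X$ to $\Gamma$. So $H^0(K)$ is the ideal of $\Gamma$ in
$\OO(\X\times_{\g}\X)$.

The sheaf $\Xi$ is resolved by the pull-back of the Koszul complex of the
diagonal of $\g$. Since $\R\mu_*\OO=\OO$, the object $\R\mu_*\Xi$ is the
corresponding Koszul complex on $\Yb_I\times\Yb_J$. As the direct image of a
sheaf it has no negative cohomology. So it is the structure sheaf of
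$\Yb_I\times_{\g}\Yb_J$.

By Lemma \ref{push}, $\R\mu_*K$ is an ideal in this structure sheaf, and it is
generated by $H^0(K)$. It is therefore the ideal of $\overline\Z$.
\end{proof}

\begin{lemma}
\label{commute}
There is an isomorphism $T_{w_0}\circ\Xi_I\cong\Xi_J\circ T_{w_0}$.
\end{lemma}

\begin{proof}
The $\OO(\X\times\X)$-module $H^0(\Xi_I)=\OO(\X\times_{\X_L}\X)$ is cyclic. By
the remark after (\ref{absorb}), so is $H^0(T_{w_0}\circ\Xi_I)$. The kernel
$T_{w_0}\circ\Xi_I$ is good, and hence globally generated. It is therefore the
structure sheaf of a closed subscheme of $\g$-pairs in $\gt\times\gt$.

By Lemma \ref{good}, this subscheme is the scheme-theoretic closure of its
regular semisimple part. So it is the reduced union of the $Z_w$ with
$w\in w_0W_I$. In the same way, $\Xi_J\circ T_{w_0}$ is the structure sheaf of
the reduced union of the $Z_w$ with $w\in W_Jw_0$. These two cosets are equal.
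\end{proof}

\begin{proof}[Proof of Theorem \ref{univ}]
The functor $\L\mu_I^*$ is fully faithful. Let $\mathcal A_I\subset\D(\gt)$ be
its image. Since $\Yb_I\to\Y_I$ is affine, $\mathcal A_I$ is the localizing
subcategory generated by the image of $\L\pi_I^*$. Each object $\L\pi_I^*E$ is a
direct summand of its own image under $\Xi_I$. So $\mathcal A_I$ is also the
localizing subcategory generated by the image of $\Xi_I$.

By Lemma \ref{commute}, the autoequivalence $T_{w_0}$ takes $\mathcal A_I$ onto
$\mathcal A_J$. Hence
\[\R\mu_{J*}\circ T_{w_0}\circ\L\mu_I^*\colon\D(\Yb_I)\lra\D(\Yb_J)\]
is an equivalence. By Proposition \ref{kernel} its kernel is
$\OO_{\overline\Z}$.

The projections from $\Z$ have finite Tor-dimension, because $\Y_P$ and
$\Y_{P^-}$ are smooth. So these two varieties become a Fourier--Mukai pair after
the faithfully flat base change $\X\to\X_L$. By Lemma \ref{descent} they form a
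Fourier--Mukai pair over $\X_L$.

It remains to prove flatness. For any $S$-module $M$, Proposition \ref{kernel}
and the flatness of $Z_{w_0}$ over $\ft$ give
\[\OO_{\overline\Z}\otimes^{\L}_SM\cong\R\mu_*(T_{w_0}\otimes_SM).\]
The right-hand side has no cohomology in negative degrees. Thus $\overline\Z$ is
flat over $\ft$, and so $\Z$ is flat over $\fc_L$.
\end{proof}

\section{Rigidity}

It remains to prove Theorem \ref{rigid}, so we now assume that $G$ is simply
laced. We use the same symbol for a representation of $B$ and the associated
vector bundle on $\gt$. Cohomology is taken on $\gt$ unless another space is
indicated.

Dilation of $\g$ makes each cohomology group a graded $G$-equivariant
$\OO(\g)$-module, with linear functions in degree one. For such a module $M$,
let $M\langle1\rangle$ be the same module with degrees raised by one, and let
$h(M)$ be the Hilbert series of $M^G$ in a variable $z$. Inequalities between
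series are meant coefficientwise.

Vanishing theorems like the following one were proved for $\N_B$ by A.~Broer
\cite{Bro}. We use Demazure's method of reduction to $\PP^1$-bundles.

\begin{lemma}
\label{roots}
Let $\beta$ be a positive root, of height $\hgt\beta$.
\begin{description}
\item[(a)] $H^i(\Li(\beta))=0$ for $i\geq1$, and $H^i(\Li(-\beta))=0$ for
$i\geq2$.
\item[(b)] The $\OO(\g)$-module $H^1(\Li(-\beta))$ is generated by its
$G$-invariant elements, and
\[h\big(H^1(\Li(-\beta))\big)\leq\frac{z^{\hgt\beta-1}}{(1-z)^{r-1}}.\]
\end{description}
\end{lemma}

\begin{proof}
Let $\alpha$ be a simple root, with reflection $s$ and minimal parabolic
subalgebra $\fp_s$. Consider the $\PP^1$-bundle
$\rho\colon G\times^B\fp_s\to\Y_s$. The variety $\gt$ is the zero divisor in it
of the tautological section of $\fp_s/\fb=\Li(\alpha)$. So for each weight
$\lambda$ there is a triangle
\begin{equation}
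\label{dem}
\R\rho_*\Li(\lambda-\alpha)\langle1\rangle\lra\R\rho_*\Li(\lambda)\lra
\R\pi_{s*}\Li(\lambda).
\end{equation}
By Bott's theorem, $\R\rho_*\Li(s\lambda-\alpha)\cong\rho_*\Li(\lambda)[-1]$
when $\langle\lambda,\alpha^\vee\rangle\geq0$. Also $\R\rho_*\Li(\lambda)=0$ when
$\langle\lambda,\alpha^\vee\rangle=-1$. Applying (\ref{dem}) to $\lambda$ and to
$\lambda-\alpha$ gives
\begin{equation}
\label{step}
H^i(\Li(\lambda-\alpha))\cong H^i(\Li(\lambda))\langle1\rangle
\qquad\text{if }\langle\lambda,\alpha^\vee\rangle=1.
\end{equation}

In an irreducible simply laced root system, each positive root is joined to the
highest root by steps of this kind. The highest root is dominant and $\gt$ has
trivial canonical bundle, so its line bundle has no higher cohomology by
Kawamata--Viehweg vanishing. This proves the first part of (a).

Similarly, $-\beta$ is reached from the negative of a simple root by
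$\hgt\beta-1$ steps $\lambda\mapsto\lambda-\alpha$ as in (\ref{step}). So for
the remaining claims we may assume that $\beta=\alpha$.

Let $E=\rho_*\Li(\alpha)$. This is the bundle on $\Y_s$ associated to the
quotient $\mathfrak{sl}_2$ of $\fp_s$, and it has a tautological section $\xi$.
Taking $\lambda=\alpha$ in (\ref{dem}) exhibits $E$ as an extension of
$\pi_{s*}\Li(\alpha)$ by $\OO\langle1\rangle$. So $E$ has no higher cohomology.

Taking $\lambda=-\alpha$ identifies $\R\pi_{s*}\Li(-\alpha)$ with the complex
$E\langle1\rangle\to\OO$, in degrees $0$ and $1$. By relative duality the map is
the pairing with $\xi$. Its image therefore contains $(\xi,\xi)$, which is a
non-zero multiple of $\alpha^2\in S^s$.

It follows that $H^i(\Li(-\alpha))=0$ for $i\geq2$, and that $H^1(\Li(-\alpha))$
is a quotient of
\[H^0(\Y_s,\OO)/(\alpha^2)=\OO(\g)\otimes_{S^W}S^s/(\alpha^2).\]
This module is generated by its invariants $S^s/(\alpha^2)$, which form a
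polynomial ring on $r-1$ generators of degree one.
\end{proof}

\begin{prop}
\label{borel}
The vector bundle $\fb$ on $\gt$ has no higher cohomology.
\end{prop}

\begin{proof}
The nilradical $\fn\subset\fb$ is filtered by the line bundles $\Li(-\beta)$
with $\beta>0$. By Lemma \ref{roots}(a), $H^i(\fn)=0$ for $i\geq2$, and
$H^1(\fn)$ is filtered by quotients of the modules $H^1(\Li(-\beta))$. Since $G$
is reductive, $H^1(\fn)$ is generated by its invariants.

Let $m_1,\ldots,m_r$ be the exponents of $\g$. The number of positive roots of
height $k$ equals the number of exponents which are at least $k$ \cite{Ko1}. So
Lemma \ref{roots}(b) gives
\begin{equation}
\label{upper}
h(H^1(\fn))\leq\sum_{\beta>0}\frac{z^{\hgt\beta-1}}{(1-z)^{r-1}}
=\sum_{j=1}^r\frac{1-z^{m_j}}{(1-z)^r}.
\end{equation}

The bundle $\fb/\fn=\ft\otimes\OO$ is trivial. Hence $H^i(\fb)=0$ for $i\geq2$,
and there is an exact sequence
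\[0\lra H^0(\fn)\lra H^0(\fb)\lra\ft\otimes\OO(\X)\lra H^1(\fn)\lra H^1(\fb)
\lra0.\]
Since $\OO(\X)^G=S$, we have $h(\ft\otimes\OO(\X))=r/(1-z)^r$. By a theorem of
B.~Kostant \cite{Ko2}, $(\g\otimes\OO(\g))^G$ is a free $S^W$-module with
generators in degrees $m_1,\ldots,m_r$. As $\fb$ is a subbundle of
$\g\otimes\OO$, this gives
\[h(H^0(\fb))\leq h(\g\otimes\OO(\X))=\sum_{j=1}^r\frac{z^{m_j}}{(1-z)^r}.\]
Combining these with (\ref{upper}), we find
\[h(H^1(\fb))\leq h(H^1(\fn))-h(\ft\otimes\OO(\X))+h(H^0(\fb))\leq0.\]
Thus $H^1(\fb)$ has no non-zero invariants. But it is a quotient of $H^1(\fn)$,
so it is generated by its invariants. Hence it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
We may assume that $P\supset B$, so that $\Y_P=\Y_I$ for some $I$. The tangent
bundle of $\Y_P$ is an extension of the bundles associated to $\g/\fp$ and
$\fp$. Its pull-back to $\gt$ therefore has a filtration whose factors are $\fb$
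and the line bundles $\Li(\beta)$ with $\beta>0$. By Lemma \ref{roots} and
Proposition \ref{borel}, this pull-back has no higher cohomology. Since
$\R\pi_{I*}\OO$ is a non-zero trivial bundle, the projection formula shows that
$T_{\Y_P}$ has none either.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BR} R.~Bezrukavnikov and S.~Riche, Affine braid group actions on
derived categories of Springer resolutions, Ann. Sci. \'Ec. Norm. Sup\'er.
{\bf 45} (2012).

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.D.~Hacon and J.~McKernan, Existence of
minimal models for varieties of log general type, J. Amer. Math. Soc. {\bf 23}
(2010).

\bibitem{BB} A.~Bodzenta and A.~Bondal, Flops and spherical functors, Compos.
Math. {\bf 158} (2022).

\bibitem{BO} A.~Bondal and D.~Orlov, Derived categories of coherent sheaves,
Proceedings of the ICM, Vol.~II, Beijing, 2002.

\bibitem{BM} W.~Borho and R.~MacPherson, Partial resolutions of nilpotent
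varieties, Ast\'erisque {\bf 101--102} (1983).

\bibitem{Br} T.~Bridgeland, Flops and derived categories, Invent. Math.
{\bf 147} (2002).

\bibitem{Bro} A.~Broer, Line bundles on the cotangent bundle of the flag
variety, Invent. Math. {\bf 113} (1993).

\bibitem{Ch} J.-C.~Chen, Flops and equivalences of derived categories for
threefolds with only terminal Gorenstein singularities, J. Differential Geom.
{\bf 61} (2002).

\bibitem{CG} N.~Chriss and V.~Ginzburg, Representation theory and complex
geometry, Birkh\"auser, 1997.

\bibitem{El} R.~Elkik, Singularit\'es rationnelles et d\'eformations, Invent.
Math. {\bf 47} (1978).

\bibitem{EGA} A.~Grothendieck, \'El\'ements de g\'eom\'etrie alg\'ebrique III,
Publ. Math. IH\'ES {\bf 11} (1961).

\bibitem{JL} Q.~Jiang and N.C.~Leung, Derived category of projectivizations and
flops, arXiv:1811.12525.

\bibitem{Kal} D.~Kaledin, Derived equivalences by quantization, Geom. Funct.
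Anal. {\bf 17} (2008).

\bibitem{KaM} S.~Katz and D.R.~Morrison, Gorenstein threefold singularities with
small resolutions via invariant theory for Weyl groups, J. Algebraic Geom.
{\bf 1} (1992).

\bibitem{Kaw} Y.~Kawamata, Flops connect minimal models, Publ. Res. Inst. Math.
Sci. {\bf 44} (2008).

\bibitem{KM} J.~Koll\'ar and S.~Mori, Birational geometry of algebraic
varieties, Cambridge University Press, 1998.

\bibitem{Ko1} B.~Kostant, The principal three-dimensional subgroup and the Betti
numbers of a complex simple Lie group, Amer. J. Math. {\bf 81} (1959).

\bibitem{Ko2} B.~Kostant, Lie group representations on polynomial rings, Amer.
J. Math. {\bf 85} (1963).

\bibitem{LNSS} M.~Lehn, Y.~Namikawa, C.~Sorger and D.~van Straten, Slodowy
slices and universal Poisson deformations, Compos. Math. {\bf 148} (2012).

\bibitem{Li} J.~Lipman, Notes on derived functors and Grothendieck duality,
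Lecture Notes in Math. {\bf 1960}, Springer, 2009.

\bibitem{Na} Y.~Namikawa, Mukai flops and derived categories II, in Algebraic
structures and moduli spaces, CRM Proc. Lecture Notes {\bf 38}, 2004.

\bibitem{Pi} H.~Pinkham, Factorization of birational maps in dimension 3, Proc.
Sympos. Pure Math. {\bf 40}, Part 2, 1983.

\bibitem{Re} M.~Reid, Minimal models of canonical 3-folds, Adv. Stud. Pure Math.
{\bf 1} (1983).

\bibitem{Sl} P.~Slodowy, Simple singularities and simple algebraic groups,
Lecture Notes in Math. {\bf 815}, Springer, 1980.

\bibitem{So} W.~Soergel, The combinatorics of Harish-Chandra bimodules, J. Reine
Angew. Math. {\bf 429} (1992).

\bibitem{VdB} M.~Van den Bergh, Three-dimensional flops and noncommutative
rings, Duke Math. J. {\bf 122} (2004).

\end{thebibliography}

\end{document}
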